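# An adversarially robust relative-error quantile summary in $\tilde O(\frac1\varepsilon\log\varepsilon n)$ words

Claude

*Autonomous unpublished manuscript*

## Abstract

A relative-error quantile summary estimates the rank of any item in a stream to within a factor $1\pm\varepsilon$. The known near-optimal summaries are randomized, and their guarantees assume that the stream does not depend on their earlier answers.

We give a comparison-based summary that needs no such assumption. Against an adversary that sees every answer and then picks the next item, it answers all queries at all times correctly with probability $1-1/\mathrm{poly}(n)$, using $O(\frac1\varepsilon\log(\varepsilon n)(\log\log n)^4)$ words. The best bound previously stated for such streams, to our knowledge, is the deterministic $O(\frac1\varepsilon\log^3\varepsilon n)$ of Zhang and Wang (CIKM 2007). Our bound is within a factor $O((\log\log n)^4)$ of what even an offline summary needs. It is also below the $\Omega(\frac1\varepsilon\log^2\varepsilon n)$ lower bound of Cormode and Veselý (PODS 2020) for deterministic summaries. For additive error, we match the bound of Karnin, Lang, and Liberty (FOCS 2016) against the same adversary.

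## 1 Introduction

A quantile summary that is queried online often influences its own input. A load balancer that acts on an estimated tail latency changes the latencies it observes next. Deterministic summaries are unaffected by this feedback, but they are provably larger than randomized ones. We show that almost all of the saving from randomization survives feedback.

Items $x_1,x_2,\dots,x_n$ arrive one per timestep from a totally ordered domain, and may only be stored and compared. We break ties by arrival time, so items are distinct. A word holds one item or an integer of $O(\log(n/\delta))$ bits, where $\delta$ is the failure probability. Logarithms are base two, and $0<\varepsilon,\delta\le\frac12$. The *rank* of $y$ at time $t$ is
$$R_t(y)=|\{s\le t: x_s\le y\}|.$$

A *weighted set* $F$ is a set of stream items with positive integer weights, and $F(y)$ is the total weight of its items that are at most $y$. After timestep $t$, a summary outputs a weighted set $F_t$. It has *additive error* $\varepsilon$ if $|F_t(y)-R_t(y)|\le\varepsilon t$ for all $y$. It has *relative error* $\varepsilon$ if $|F_t(y)-R_t(y)|\le\varepsilon R_t(y)$ for all $y$.

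A quantile query for rank $\rho$ is answered by the least item $y$ with $F_t(y)\ge\rho$, or by the stream maximum if there is none. The resulting rank error is $O(\varepsilon t)$ or $O(\varepsilon\rho)$, respectively.

An *adversary* has unlimited computing power. It sees $F_1,\dots,F_t$, and hence the answer to every possible query, before it chooses $x_{t+1}$. It does not see the summary's coins. A summary is *robust* if its guarantee holds against every adversary. This is the model of Ben-Eliezer, Jayaram, Woodruff, and Yogev [1]. A summary is *oblivious* if its guarantee is claimed only for streams fixed in advance.

### 1.1 Previous work

For additive error, the deterministic summary of Greenwald and Khanna [10] uses $O(\frac1\varepsilon\log\varepsilon n)$ words. Felber and Ostrovsky [8] gave an oblivious summary of $O(\frac1\varepsilon\log\frac1\varepsilon)$ words and asked whether its guarantee could be made deterministic. Cormode and Veselý [6] ruled this out by proving that the bound of [10] is optimal. Karnin, Lang, and Liberty [14] reduced the oblivious bound to $O(\frac1\varepsilon\log\log\frac1{\varepsilon\delta})$ for all queries at one time. Over a bounded integer universe, outside the comparison model, $O(1/\varepsilon)$ words suffice deterministically [12].

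For relative error, even an offline summary must store $\Omega(\frac1\varepsilon\log\varepsilon n)$ items [4, 5]. The published deterministic bounds are $O(\frac1\varepsilon\log^3\varepsilon n)$ [16] and $\Omega(\frac1\varepsilon\log^2\varepsilon n)$ [6].

Among oblivious relative-error summaries, Cormode, Karnin, Liberty, Thaler, and Veselý [4] obtained $O(\frac1\varepsilon\log^{3/2}\varepsilon n)$ words for one query and constant $\delta$. Gribelyuk, Sawettamalya, Wu, and Yu [11] reached $\tilde O(\frac1\varepsilon\log\varepsilon n)$. Domes and Veselý [7] sharpened this to
$$O\Big(\tfrac1\varepsilon\log(\varepsilon n)\cdot\log\log\tfrac1\delta\cdot\big(\log\tfrac1\varepsilon+\log\log\varepsilon n+\log\log\tfrac1\delta\big)\Big).$$

Adaptivity is a real danger in this setting. Ben-Eliezer and Yogev [2] showed that an adversary who sees a random sample from a large ordered domain can make its quantiles badly wrong.

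The general methods of [1, 13, 15] make an algorithm robust at a cost that depends on how often its answer must change. For relative error the answer can change in every timestep, as it does on a decreasing stream. Merge-and-reduce is robust [3], but it costs additional logarithmic factors.

### 1.2 Our results

Our main result is the following.

**Theorem 1.1.** *For $n\ge2/\varepsilon$ there is a comparison-based summary of*
$$O\Big(\tfrac1\varepsilon\,\log(\varepsilon n)\,\big(\log\log\tfrac n\delta\big)^4\Big)$$
*words that, against any adversary, with probability at least $1-\delta$ has relative error $\varepsilon$ at all times $t\le n$ simultaneously. It need not know $n$ in advance.*

For constant $\varepsilon$ and $\delta=1/\mathrm{poly}(n)$, the robust space complexity is therefore $\log^{1+o(1)}n$, whereas the deterministic complexity is $\Omega(\log^2n)$.

Section 2 treats additive error, which is much easier and is needed later. Section 3 reduces the relative-error problem to a subproblem that covers one range of ranks. Section 4 solves that subproblem robustly and contains the main new idea. Section 5 discusses the relation to earlier work. An oblivious component, assembled from known techniques, is in appendix A.

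## 2 A simple robust summary

The additive summary has three components: sealing, the KLL summary, and pruning.

### 2.1 Sealing

Suppose an algorithm runs an instance of an oblivious summary with fresh coins. We call the instance *sealed* if nothing outside it depends on its coins or memory until it is *opened*. On opening, it produces one output and is destroyed. The following observation underlies sketch switching [1].

**Lemma 2.1.** *If an algorithm runs at most $M$ sealed instances, each with failure probability $\delta$ on fixed streams, then against any adversary all opened instances are correct with probability at least $1-M\delta$.*

*Proof.* Number the instances in order of creation. Fix the adversary's coins and all coins except those of instance $j$. Until instance $j$ is opened, the execution outside it is then determined. In particular, its parameters, its input, and whether it is ever opened do not depend on its coins. So it is opened and incorrect with probability at most $\delta$. Sum over $j$. ∎

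### 2.2 KLL summary and pruning

We use the result of Karnin, Lang, and Liberty [14] in the following form. On a fixed stream, using $O(\frac1\varepsilon\log\log\frac1{\varepsilon\delta})$ words, one can output a weighted set that has additive error $\varepsilon$ at the end of the stream with probability at least $1-\delta$. The weighted set is obtained by asking for $O(1/\varepsilon)$ evenly spaced quantiles.

To *cap* a weighted set $F$ at an integer $c$ is to replace it by $\min(F,c)$. Capping never increases the error at a point where the true count is at most $c$.

**Lemma 2.2.** *Given a weighted set $F$, an accuracy $\alpha\le1$, a floor $r>0$, and a cap $c$, one can compute a weighted set $F'$ of $O(\frac1\alpha\log(2+c/r))$ items such that for all $y$,*
$$0\le \min(F(y),c)-F'(y)\le\alpha(F(y)+r).$$

*Proof.* Let $g_0=0$ and $g_{j+1}=g_j+\lfloor\alpha(g_j+r)\rfloor+1$. Round $\min(F,c)$ down to the nearest $g_j$. The size bound holds because $g_j+r$ grows by a factor of at least $1+\alpha$ at each step. ∎

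We call this *pruning with parameters* $(\alpha,r,c)$.

### 2.3 Our summary

The construction adapts the difference estimators of Woodruff and Zhou [15]. A short piece of the stream needs only a coarse summary, so all dyadic lengths together cost little.

**Lemma 2.3.** *For streams of at most $m$ items, there is a robust summary of $O(\frac1\varepsilon\log\log\frac1{\varepsilon\delta})$ words that with probability at least $1-\delta$ satisfies $|F_t(y)-R_t(y)|\le\varepsilon m$ for all $t$ and $y$.*

*Proof.* Let $b=\max(1,\lfloor\varepsilon m/2\rfloor)$, and let $J$ be least with $b2^J\ge m$. Then $b2^J<2m$ and $2^J\le8/\varepsilon$.

For each $i=0,\dots,J$, cut the stream into consecutive pieces of length $b2^{J-i}$. Give each piece a sealed KLL instance with accuracy $\varepsilon_i=\varepsilon2^{i/2}/16$ and failure probability $\varepsilon\delta/16$. Open the instance when its piece is complete, and retain the latest output for each $i$.

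Apart from fewer than $b$ final items, any prefix is a disjoint union of retained pieces, at most one for each $i$. We output the sum of their weighted sets.

There are at most $16/\varepsilon$ instances, so by lemma 2.1 all are correct with probability at least $1-\delta$. The error is then at most
$$(b-1)+\sum_i\varepsilon_i\cdot 2m2^{-i}\le\frac{\varepsilon m}2+\frac{\varepsilon m}8\sum_i2^{-i/2}\le\varepsilon m.$$
The space bound follows from $\sum_i1/\varepsilon_i=O(1/\varepsilon)$. ∎

The bound $m$ can be removed by replacing prefixes with their summaries, as in [8].

**Theorem 2.4.** *There is a robust summary of $O(\frac1\varepsilon\log\log\frac1{\varepsilon\delta})$ words that, at each fixed time, has additive error $\varepsilon$ with probability at least $1-\delta$. With $O(\frac1\varepsilon\log\log\frac{\log n}{\varepsilon\delta})$ words, the guarantee holds at all times $t\le n$ simultaneously.*

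*Proof.* Store $x_1$ exactly. Phase $j\ge0$ consists of timesteps $2^j+1,\dots,2^{j+1}$. At its start, prune the current output with parameters $(\varepsilon,2^j,2^j)$. During the phase, output this set plus the output of a new copy of lemma 2.3 with $m=2^j$, capped at $2^j$.

Phase $j$ adds error $O(\varepsilon2^j)$ if its copy succeeds, and $O(2^j)$ otherwise. So the error at time $t$ is $O(\varepsilon t)$ provided that the last $\lceil\log\frac1\varepsilon\rceil+1$ phases succeed. Take a union bound over those phases for the first claim, and over all phases for the second. Then rescale $\varepsilon$. ∎

### 2.4 Caveats

Two features of additive error were essential here: short pieces can be summarized coarsely, and old pieces eventually become negligible. Relative error has neither feature. The items below a query may all be very recent, or very old, or spread thinly over the entire stream.

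We could still seal a relative-error summary for every dyadic piece. That keeps about $\log n$ full-size summaries and does not get below $\log^2n$. The next two sections replace this extra logarithm by a power of $\log\log n$.

## 3 A relative-error summary

It is convenient to solve a slightly more general problem. Given a length bound $N$ and an integer *floor* $1\le r\le N$, we want
$$|F_t(y)-R_t(y)|\le\varepsilon\,(R_t(y)+r)\qquad\text{for all }t\le N\text{ and all }y.\tag{1}$$
Let $\Gamma$ be the least power of two that is at least $C_0\log\frac N{\varepsilon\delta}$, where $C_0$ is a sufficiently large constant. Put $\Lambda=\log\Gamma$ and $\alpha=\varepsilon/200$.

The summary consists of *rows*. Row $i$ is responsible for ranks between about $r_i=\Gamma^ir$ and $r_{i+1}$. Once enough small items have arrived, these ranks belong to queries that the row below used to handle. Row $i$ can then discard its history and substitute an old estimate from the row below.

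A row with a long history needs more space. We allocate space so that the rows' shares telescope, following Gribelyuk et al. [11].

### 3.1 Algorithm description

**Cores.** Each row runs a data structure that we call a core. A core with parameters $(\alpha,r,\Gamma)$, where $r,1/\alpha\le2^\Gamma$, receives at most $2^\Gamma$ items. They are divided online into *blocks* of at most $r$ items each, and blocks may be empty. Each block begins with an integer *label* $d$, and the labels satisfy
$$\Lambda\le d\le\Gamma,\qquad\sum_{\text{blocks}}2^{-d}\le\tfrac12.\tag{2}$$

Let $G(y)$ count the items received so far that are at most $y$. The core maintains a weighted set $C$ of its input items. It is *correct at $y$* if, at all times,
$$G(y)\le4\Gamma r\quad\Longrightarrow\quad|C(y)-G(y)|\le\alpha\,(G(y)+r).$$

The items, block boundaries, and labels may all depend on the core's earlier outputs. We use two kinds of core.

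- A core is *pointwise* if, for each $y$ fixed in advance, it is correct at $y$ with probability at least $1-2^{-\Gamma}$.
- A core is *robust* if, with probability at least $1-2^{-\Gamma}$, it is correct at all $y$.

A core has *cost* $\sigma$ if it uses at most $\sigma d$ words during a block with label $d$. While changing blocks it may use the larger of the two allowances.

**Rows and periods.** Let $I\ge 0$ be least with $r_{I+1}\ge2N$, and put $c_i=4r_{i+1}$. There are rows $0,\dots,I$ and a dummy row $I+1$.

Each row divides time into *periods*, and each period has a *marker*. The first marker is $+\infty$. Rows $0$ and $I+1$ have only one period. A period of any other row $i$ ends once $c_i$ stream items that are at most its marker have arrived during it.

In each period, row $i\le I$ runs a new core with parameters $(\alpha,r_i,\Gamma)$. This core receives $x_t$ exactly when $x_t$ is at most the current marker of row $i+1$.

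Each period also has a *prefix estimate*, which is zero for the first period. The *estimate* $E_i$ of row $i$ is the sum of

1. the prefix estimate of the previous period,
2. the last output of the previous period's core, pruned with parameters $(\alpha,r_i,c_i)$, and
3. the output of the current core.

In the first period only the third term is present.

Periods end after all rows have formed their estimates for the timestep. When a period of row $i$ ends, the next marker is the least item $m$ with $E_{i-1}(m)\ge2r_i$. The next prefix estimate is $E_{i-1}$ pruned with parameters $(\alpha,r_i,4r_i)$.

**Labels.** Row $i\le I$ keeps a counter $\nu_i$, initially zero. Define
$$\varphi_{I+1}=1,\qquad\varphi_i=\nu_i+\varphi_{i+1}.$$
When a period of row $i$ ends, $\nu_i$ is reset to zero. When a period of row $i+1$ ends and that of row $i$ does not, $\nu_i$ is increased by the value that $\varphi_{i+1}$ had in that timestep. By downward induction on $i$, the quantity $\varphi_i$ never decreases within a period of row $i$.

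The current label of row $i$ is
$$d_i=\lfloor\log\varphi_i\rfloor-\lfloor\log\varphi_{i+1}\rfloor+4\Lambda.$$
The row begins a new block at the start of a timestep in any of three cases: a period of row $i$ or $i+1$ begins, one of the two rounded logarithms has changed, or the current block has $r_i$ items.

The algorithm aborts if a required marker does not exist or if $\varphi_0>(\Gamma+2)^{I+1}$. An aborted algorithm outputs the empty set from then on.

**Output.** Let $\theta_0=0$ and $\theta_i=r_i/2$ for $i\ge1$. Write $[x]_i=\min(\max(x,\theta_i),\theta_{i+1})-\theta_i$. The output is the weighted set
$$F_t(y)=\sum_{i=0}^I[E_i(y)]_i.$$

### 3.2 Error analysis

We first check that the cores receive legal inputs. We then show that correct cores give correct rows, and that correct rows give (1).

**Lemma 3.1.** *Until the algorithm aborts, the labels given to each core satisfy (2).*

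*Proof.* We have $(I+1)\Lambda\le\log(2N/r)+\Lambda$ and $1\le\varphi_{i+1}\le\varphi_i\le\varphi_0\le(\Gamma+2)^{I+1}$. Hence
$$4\Lambda\le d_i\le2\log(2N)+6\Lambda<\Gamma,$$
and each rounded logarithm takes at most $\Gamma$ values.

Fix a period of row $i$. Within it, fix the stretch of time in which $\lfloor\log\varphi_i\rfloor$ has a given value $e$. Let $Q$ be a period of row $i+1$ that meets the stretch, and let $\varphi^*(Q)$ be the value of $\varphi_{i+1}$ in their last common timestep.

Row $i$ receives at most $c_{i+1}=4\Gamma^2r_i$ items during $Q$. So at most $1+\Gamma+4\Gamma^2\le5\Gamma^2$ blocks begin in the common timesteps. Each of them has $2^{-d}\le\Gamma^{-4}2^{-e}\varphi^*(Q)$.

The sum of $\varphi^*(Q)$ over all such $Q$ is at most the value of $\varphi_i$ at the end of the stretch, which is less than $2^{e+1}$. Thus the stretch contributes at most $10/\Gamma^2$ to the sum in (2). All stretches together contribute at most $10/\Gamma\le\frac12$. ∎

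In the next three lemmas we assume that every core is correct at every $y$.

**Lemma 3.2.** *The following hold up to any time that the algorithm reaches.*

*(a) For $1\le i\le I$, every required marker of row $i$ exists and is at most the previous one. When it is chosen, its rank is in $[r_i,3r_i]$.*

*(b) If $y$ is at most the marker of row $i+1$ in timestep $t$, and $R_t(y)<c_i$, then*
$$|E_i(y)-R_t(y)|\le3\alpha R_t(y)+20\alpha r_i.$$

*Proof.* We use induction on time.

Suppose that (b) holds at time $s$ and a period of row $i$ ends then. Let $z$ be the item of rank $3r_i$. At least $c_i$ items are at most the old marker, so $z$ exists and is at most that marker. Also $3r_i<c_{i-1}$. So (b) for row $i-1$ gives, for every $y\le z$,
$$|E_{i-1}(y)-R_s(y)|\le9\alpha r_i+20\alpha r_{i-1}\le10\alpha r_i\le r_i.$$
It follows that the new marker exists, is at most $z$, and has rank at least $r_i$. This proves (a). For every $y$ up to the new marker, pruning adds error at most $5\alpha r_i$. So the new prefix estimate is within $15\alpha r_i$ of $R_s(y)$ at these points.

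Now suppose that (a) holds for the markers chosen before timestep $t$, and let $y$ be as in (b). The markers of row $i+1$ never increase, so every stream item that is at most $y$ was given to row $i$. If row $i$ is in its first period, (b) follows from the correctness of its core.

Otherwise, let the previous period have begun just after time $s$. At least $c_i$ items are at most its marker, so $y$ is below that marker. Write $R_t(y)=R_s(y)+G'(y)+G(y)$, where $G'$ and $G$ are the counts for the previous and current cores. The three terms of $E_i(y)$ have errors at most
$$15\alpha r_i,\qquad3\alpha(G'(y)+r_i),\qquad\alpha(G(y)+r_i).$$
Their sum gives (b). ∎

**Lemma 3.3.** *The algorithm does not abort.*

*Proof.* Markers exist by lemma 3.2, so it remains to bound $\varphi_0$.

We claim that a period $Q$ of row $i+1$ meets at most $\Gamma+2$ periods of row $i$. Consider a period $P$ of row $i$ that starts strictly after $Q$ starts and ends within $Q$. When the marker of $P$ was chosen, its rank was at most $3r_i<r_{i+1}$. It is therefore below the marker of $Q$, and the $c_i$ items counted by $P$ are also counted by $Q$. There can be at most $c_{i+1}/c_i=\Gamma$ such periods $P$, which proves the claim.

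Let $\Phi_i$ be the sum, over the periods of row $i$ so far, of the last value of $\varphi_i$ in the period. The term for a period $P$ is at most the sum of the terms for the periods of row $i+1$ that meet $P$. Hence $\Phi_i\le(\Gamma+2)\Phi_{i+1}$. Since $\Phi_{I+1}=1$, we get $\varphi_0\le\Phi_0\le(\Gamma+2)^{I+1}$. ∎

**Lemma 3.4.** *The output satisfies (1).*

*Proof.* Write $R=R_t(y)$. Since $\theta_{I+1}\ge N$, we have $R=\sum_i[R]_i$. We compare this sum with $F_t(y)$ term by term.

If $R\ge r_{i+1}$, apply lemma 3.2(b) to the item of rank $r_{i+1}$. This item is at most $y$, and by (a) it is at most the marker of row $i+1$. We get $E_i(y)\ge\theta_{i+1}$, so term $i$ has no error.

If $R<r_{i+1}$, then $y$ is below the marker of row $i+1$, and lemma 3.2(b) applies to $y$ itself. If moreover $i\ge1$ and $R\le r_i/4$, then $E_i(y)\le\theta_i$, and again term $i$ has no error.

This leaves $i=0$ and at most two indices $i\ge1$ with $r_i/4<R<r_{i+1}$. The first contributes error at most $3\alpha R+20\alpha r$. Each of the others contributes at most $83\alpha R$. The total is at most $\varepsilon(R+r)$. ∎

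### 3.3 Space complexity

**Theorem 3.5.** *With cores of cost $\sigma\ge1/\alpha$, the algorithm uses $O(\sigma(\log\frac Nr+\Lambda))$ words. It satisfies (1) with probability at least $1-\delta$ against every adversary if the cores are robust, and on every fixed stream if they are pointwise.*

*Proof.* Row $i$ stores one core and $O(\Lambda/\alpha)$ further words, for a total of $O(\sigma d_i)$. The labels telescope:
$$\sum_{i=0}^Id_i=\lfloor\log\varphi_0\rfloor+4\Lambda(I+1)=O\big(\log\tfrac Nr+\Lambda\big).$$
Changing blocks costs at most another factor of two.

At most $2N^2$ cores are created. Each uses fresh coins, and the rest of the algorithm sees only its outputs. So the rest of the algorithm, together with the source of the stream, is a legal adversary for that core by lemma 3.1. For robust cores, a union bound gives failure probability at most $2N^22^{-\Gamma}\le\delta$.

On a fixed stream, all counts and estimates are step functions that jump only at the stream's items. So it suffices for each core to be correct at $N$ points fixed in advance. For pointwise cores the failure probability is then at most $2N^32^{-\Gamma}\le\delta$.

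Lemmas 3.3 and 3.4 complete the proof. ∎

Appendix A constructs a pointwise core of cost $O(\Lambda^2/\alpha)$. This gives the oblivious summary that we will seal.

**Corollary 3.6.** *For any real floor $0<r\le N$, there is an oblivious summary that satisfies (1) with probability at least $1-\delta$ and uses $O(\frac{\Lambda^2}\varepsilon(\log\frac Nr+\Lambda))$ words.*

*Proof.* If $r\ge1$, round it down and apply theorem 3.5. If $r<1$, use floor $1$ and accuracy $\varepsilon/2$, and note that $F_t(y)=0$ whenever $R_t(y)=0$. ∎

## 4 A robust core

Fix core parameters $(\alpha,r,\Gamma)$, and let $c=4\Gamma r$. We make the blocks the leaves of a binary tree and give each node a sealed summary. The question is what each node should read.

If every node reads all the blocks below it, then each of the $d$ nodes on the current path can need space proportional to $d$. If every node reads only its two children, then errors compound $d$ times, and every node needs accuracy $\alpha/d$. Either choice costs about $d^2/\alpha$.

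We instead let a node at depth $a$ read from $h(a)$ levels below it, where $h(a)$ is the largest power of two dividing $a$. This choice has three properties.

- The sum $\sum_{a\le d}h(a)$ is $O(d\log d)$, which bounds the space.
- Since $h(a+h(a))\ge2h(a)$, errors compound only $O(\Lambda)$ times.
- A node reads at most $2^{h(a)}$ inputs, and those inputs can afford floors small enough to be added up.

### 4.1 Algorithm description

**The tree.** Assign to a block with label $d$ the leftmost dyadic interval of length $2^{-d}$ that lies to the right of all earlier ones, starting from $0$. Each assignment skips less than its own length. By (2), all intervals fit in $[0,1)$.

These intervals are the *leaves*. Dyadic subintervals of $[0,1)$ that strictly contain a leaf are *internal nodes*. A node of length $2^{-a}$ has depth $a$.

A node becomes *live* when its first block begins. It *closes* when a block outside it begins, with deeper nodes closing first. The live nodes thus form the path to the current leaf.

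The *sources* of an internal node at depth $a\ge1$ are its descendants at depth $a+h(a)$, together with its descendant leaves at smaller depths. There are at most $2^{h(a)}$ sources, and they partition the node's items.

**Sealed summaries.** Let $\eta=\alpha/(8\Lambda)$. Each live node other than the root runs a sealed instance of corollary 3.6, with accuracy $\eta$ and failure probability $2^{-4\Gamma}$. The other parameters are as follows.

| Node | Input | Length bound | Floor |
|---|---|---|---|
| leaf at depth $d$ | its block | $r$ | $4^{-d}r/\Gamma$ |
| internal node at depth $a$ | the reports of its sources | $2^{h(a)}c$ | $4^{-h(a)}r/\Gamma$ |

When a node $v$ closes, we open its instance and cap the output at $c$. The result is the *report* $P_v$. We feed $P_v$ to every ancestor that has $v$ as a source, inserting each item as many times as its weight. Because of the cap, the length bounds always hold.

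We also prune $P_v$ with parameters $(\eta,r/\Gamma,c)$ and keep the pruned report until the parent of $v$ closes.

**Output.** The kept reports belong to the closed children of live nodes. There is at most one such child at each depth, and together they partition the completed blocks.

For the current block we run a separate copy of lemma 2.3, with $m=r$, accuracy $\alpha/2$, and failure probability $2^{-4\Gamma}$. The core outputs the sum of this copy's output and the kept reports.

### 4.2 Error analysis

By (2) there are at most $2^\Gamma$ blocks and at most $\Gamma2^\Gamma$ nonroot nodes. So by lemmas 2.1 and 2.3, with probability at least $1-2^{-\Gamma}$ every opened instance and every copy of lemma 2.3 is correct. We assume this event from now on. The rest of the argument is deterministic, so it applies to every $y$, however $y$ was chosen.

Fix a time and a point $y$ with $G(y)\le c$. Let $G_v$ count the items that are at most $y$ in the blocks below $v$, and put $u=\eta r/\Gamma$. Since $G_v\le c$, capping never increases an error at $y$. A closed leaf $v$ at depth $d$ therefore satisfies
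$$|P_v(y)-G_v|\le\eta G_v+u4^{-d}.\tag{3}$$

**Lemma 4.1.** *If $v$ is a closed internal node at depth $a$, and $h=h(a)=2^q$, then*
$$|P_v(y)-G_v|\le\big((1+\eta)^{\Lambda+2-q}-1\big)G_v+4u\,4^{-h}.$$

*Proof.* We use induction in order of closing. Note that $q\le\Lambda$. Put $\gamma=(1+\eta)^{\Lambda+1-q}-1$, which is at least $\eta$.

An internal source of $v$ has depth $a+h$, which is divisible by $2h$. By induction, such a source $w$ has error at most $\gamma G_w+4u16^{-h}$. There are at most $2^h$ of them, so their additive terms total at most
$$4u\,8^{-h}\le2u\,4^{-h}.$$

A leaf source $w$ has depth $d_w>a\ge h$. The lengths $2^{-d_w}$ of these leaves sum to at most $2^{-a}$. By (3), their additive terms total at most
$$u\sum_w4^{-d_w}\le u\,2^{-a-1}2^{-a}\le\tfrac12u\,4^{-h}.$$

Let $H$ be the rank of $y$ in the input to the instance at $v$. The sources partition the items of $v$, so
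$$|H-G_v|\le\gamma G_v+\tfrac52u\,4^{-h}.$$
The instance adds error at most $\eta H+u4^{-h}$. The total error is therefore at most
$$\big((1+\eta)(1+\gamma)-1\big)G_v+\big(\tfrac52(1+\eta)+1\big)u\,4^{-h}.$$
This gives the claim, since $\eta\le\frac15$. ∎

**Lemma 4.2.** *The core is robust.*

*Proof.* By (3) and lemma 4.1, every report has error at most $2\eta(\Lambda+2)G_v+u$. Pruning adds at most $\eta(2G_v+u)+u$. So every kept report has error at most $(2\Lambda+6)\eta G_v+3u$.

There are at most $\Gamma$ kept reports, and they cover disjoint sets of items. The current block adds error at most $\alpha r/2$. Hence
$$|C(y)-G(y)|\le(2\Lambda+6)\eta\,G(y)+3\eta r+\tfrac12\alpha r\le\alpha(G(y)+r).\qquad∎$$

### 4.3 Space complexity

**Lemma 4.3.** *The core has cost $O(\Lambda^4/\alpha)$.*

*Proof.* For every sealed instance, the length bound, inverse accuracy, and inverse failure probability are all $2^{O(\Gamma)}$. Its own parameter $\Lambda$ in corollary 3.6 is therefore $O(\Lambda)$.

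Let the current label be $d$. At a live internal node of depth $a$, the ratio of length bound to floor is $4\Gamma^28^{h(a)}$. That node uses $O(\frac{\Lambda^2}\eta(h(a)+\Lambda))$ words. Each power of two contributes at most $d$ to $\sum_{1\le a<d}h(a)$, so this sum is at most $d(\Lambda+1)$. The internal nodes together use
$$O(\Lambda^3d/\eta)=O(\Lambda^4d/\alpha)$$
words.

The remaining parts are smaller. The live leaf uses $O(\Lambda^2d/\eta)$ words, the kept reports use $O(\Lambda d/\eta)$, and the copy of lemma 2.3 uses $O(\Lambda/\alpha)$. An unpruned report is no larger than the instance that produced it, and it is discarded as soon as it has been fed and pruned. ∎

*Proof of theorem 1.1.* First suppose that $n$ is known. Apply theorem 3.5 with robust cores, $N=n$, floor $r=\lfloor1/\varepsilon\rfloor$, and accuracy $\varepsilon/3$. Then $\Lambda=O(\log\log\frac n\delta)$.

The error at $y$ is an integer of absolute value at most $(\varepsilon R_t(y)+1)/3$. It is zero if $\varepsilon R_t(y)<1$, and it is at most $\varepsilon R_t(y)$ otherwise.

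The space is $O(\frac{\Lambda^4}\varepsilon(\log\varepsilon n+\Lambda))$, which is the claimed bound when $\log\varepsilon n\ge\Lambda$. When $\log\varepsilon n<\Lambda$, the deterministic summary of $O(\frac1\varepsilon\log^3\varepsilon n)$ words [16] already meets the bound.

If $n$ is unknown, cut the stream into consecutive segments of lengths $\lceil2^{2^j}/\varepsilon\rceil$ for $j=0,1,\dots$. Summarize segment $j$ with failure probability $\delta/2^{j+1}$, keep its last output, and add the outputs together. Addition preserves relative error. The space bounds grow geometrically in $j$, so their sum is dominated by the last segment, for which $2^j=O(\log\varepsilon n)$. ∎

## 5 Discussion

Felber and Ostrovsky [8] asked whether a summary of randomized size can have the deterministic guarantee. Taken literally it cannot [6]. Theorems 1.1 and 2.4 show that very little has to be given up. At almost the oblivious size, a summary can be correct for every query, at every time, on inputs that react to its answers. It needs only private coins and a small probability of ever failing.

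Much of our construction is borrowed.

- Replacing a prefix by the estimate of an earlier row comes from [8].
- Splitting by rank, restarting a rank range, condition (2), and the telescoping allocation of space adapt the scheme of Gribelyuk et al. [11]. Our version treats the core as a black box whose outputs may all be revealed, which lets us use the same reduction twice.
- Sealing comes from [1], and lemma 2.3 follows [15].
- The map $a\mapsto a+h(a)$ is the one used in Fenwick trees [9].

The new ingredient is the robust core. It applies that map to the depths of a merge tree and matches each node's floor to its number of sources. An item then passes through only $O(\Lambda)$ sealed summaries on its way to the output, and those summaries are small on average.

Three questions remain open. We do not know whether robustness has any superconstant cost for relative error: our bound leaves a factor $\Lambda^4$ above the offline optimum, of which $\Lambda^2$ comes from the oblivious component. We have not optimized the update time. Finally, our summary handles one stream, and we do not know whether the same space suffices when an adversary also chooses how summaries are merged.

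## A A pointwise core

This core combines the compaction schedule of [4], in the resizable form of [11], with the geometrically decreasing buffer sizes of [14]. We give the whole proof because the guarantee must hold when the input depends on the core's own outputs.

Let $c=4\Gamma r$, and define
$$h_1=\Big\lfloor\log\frac{\alpha r}{100\Gamma}\Big\rfloor,\qquad h_0=\max\big(0,\,h_1-\lceil\log\tfrac1\alpha\rceil\big),\qquad h_2=\max(0,\lceil\log\alpha c\rceil).$$
There are levels $h_0,\dots,h_2$, and an item at level $h$ has weight $2^h$. Each input item enters level $h_0$ independently with probability $2^{-h_0}$. The core aborts if the weight entering in one block exceeds $2r$. Level $h_2$ keeps only its $\lceil2c/2^{h_2}\rceil$ smallest items. The output consists of all stored items with their weights.

For $h<h_2$, put $s_h=\max(h_1-h,0)$. Call level $h$ *heavy* if $s_h=0$ and *light* otherwise. There are at most $4\Lambda$ heavy levels. With $d$ the current label, define
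$$K_h=\begin{cases}\lceil100\Lambda/\alpha\rceil&\text{if }h\text{ is heavy},\\[2pt] \lceil(100/\alpha)(3/4)^{s_h}\rceil&\text{if }h\text{ is light},\end{cases}\qquad b_h=d+2\Lambda+2s_h.$$
The numbers $K_h$ are at least $2$ and are nondecreasing in $h$. Level $h$ also has a binary fraction $z_h$, initially zero.

After each arrival or change of label, we visit the levels $h<h_2$ in increasing order. If level $h$ holds more than $(b_h+1)K_h$ items, we *compact* it as follows.

1. Increase $z_h$ to the next larger multiple of $2^{-b_h}$. Let its last nonzero bit be in position $j$. We call $j$ the *index* of the compaction.
2. Keep the smallest $jK_h$ or $jK_h+1$ items, whichever leaves an even number to remove.
3. Sort the removed items. Move those in odd positions or those in even positions to level $h+1$, according to a fair coin, and discard the others.

A compaction removes at least $K_h$ items and preserves total weight.

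**Lemma A.1.** *At all times $z_h\le\frac12$, so every index is positive.*

*Proof.* The weight removed from level $h$ during a block is at most $2r$ plus the weight held by levels up to $h$ when the block began. Each compaction removes weight at least $2^hK_h$. Writing $s=s_h$, the number of compactions in the block is at most
$$\frac{2r}{2^hK_h}+\sum_{\ell\ge0}2^{-\ell}\big(\Gamma+2\Lambda+2(s+\ell)+1\big)\le4\Gamma(8/3)^s+2\Gamma+4\Lambda+4s+6\le\Gamma^24^s.$$
Each compaction increases $z_h$ by at most $2^{-b_h}=2^{-d}\Gamma^{-2}4^{-s}$. So the block increases $z_h$ by at most $2^{-d}$. Now apply (2). ∎

Fix $y$. Call a compaction *important* if it removes an item that is at most $y$. Let $W_h$ be the total weight of the items that are at most $y$ and have entered level $h$ so far.

**Lemma A.2.** *Level $h$ has had at most $2W_h/(2^hK_h)$ important compactions.*

*Proof.* A compaction of index $j$ changes bit $j$ of $z_h$ from zero to one. It clears all later bits and leaves earlier bits unchanged. If the compaction is important, mark bit $j$ until that bit is cleared.

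While bit $j$ is marked, the level holds at least $jK_h$ items that are at most $y$. This is true when the mark is made, and every compaction that does not clear the bit has index greater than $j$.

Suppose that a compaction of index $j'$ clears $p\ge1$ marked bits. One of them is in position at least $j'+p$. So the compaction removes at least $pK_h-1\ge pK_h/2$ items that are at most $y$. Likewise, if $p$ marks remain at the end, then at least $pK_h$ such items remain in the level.

Thus each mark accounts for at least $K_h/2$ of the $W_h/2^h$ such items that have entered the level. ∎

**Lemma A.3.** *The core is pointwise and has cost $O(\Lambda^2/\alpha)$.*

*Proof.* The heavy levels use $O(\Lambda^2d/\alpha)$ words. The light levels and level $h_2$ use $O(d/\alpha)$. It remains to bound the error at a fixed $y$.

*Sampling.* If $h_0=0$, sampling is exact. Otherwise $2^{h_0}\le\alpha^2r/(100\Gamma)$. Each item is chosen before its coin is tossed, so the successive items that are at most $y$ receive independent coins. By the Chernoff bound, the sampled weight among the first $g$ of them differs from $g$ by more than $\frac\alpha4(g+r)$ with probability at most
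$$2\exp\Big(-\frac{\alpha^2(g+r)}{48\cdot2^{h_0}}\Big)\le2e^{-2\Gamma}.$$
Similarly, a given block causes an abort with probability at most $e^{-33\Gamma}$.

*Compactions.* An important compaction at level $h$ changes the estimate at $y$ by $0$ or $\pm2^h$, with conditional mean zero. Other compactions do not change it. Whether a compaction is important is determined before its coin is tossed. By Azuma's inequality, the first $m$ important compactions at level $h$ cause total error exceeding $2^h\sqrt{8\Gamma m}$ with probability at most $2e^{-4\Gamma}$.

Take a union bound over $g\le c$, the at most $2^\Gamma$ blocks, the $O(\Gamma)$ levels, and $m\le2^\Gamma$. With probability at least $1-2^{-\Gamma}$, none of these events occurs. Assume that this is so, and consider any time with $G=G(y)\le c$.

Let $D_h$ be the total compaction error at level $h$. By lemma A.2,
$$|D_h|\le\frac{2W_h}{K_h}\le\frac{\alpha W_h}{50\Lambda}\qquad\text{if }h\text{ is heavy},$$
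$$|D_h|\le\sqrt{16\Gamma\,2^hW_h/K_h}\le\frac\alpha{25}\Big(\frac23\Big)^{s_h/2}\sqrt{rW_h}\qquad\text{if }h\text{ is light}.$$
Over any set of levels that satisfy $W_h\le2(G+r)$, these bounds sum to at most $\frac\alpha2(G+r)$.

We have $|W_{h_0}-G|\le\frac\alpha4(G+r)$ and $W_{h+1}\le W_h+D_h$. Induction on $h$ therefore gives $W_h\le G+\alpha(G+r)\le2(G+r)$ for every level.

In particular $W_{h_2}\le c+\alpha(c+r)\le2c$, so level $h_2$ has discarded no item that is at most $y$. The output at $y$ is thus $W_{h_0}+\sum_hD_h$, which is within $\alpha(G+r)$ of $G$. ∎
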